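\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\bigskip\noindent\textbf{Definition: }}
\newcommand\rem{\bigskip\noindent\textbf{Remark: }}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\osc{\operatorname{osc}}
\newcommand\dist{\operatorname{dist}}

\title{Differentiable rigidity of reducible quasiperiodic cocycles with any number of frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent Abstract: Consider a $C^\infty$ (resp. analytic) linear cocycle over a translation of $\T^d$, conjugate to a constant by a continuous map. We prove that the conjugation is $C^\infty$ (resp. analytic) if the frequencies and the exponents satisfy a diophantine condition. The number of frequencies, the dimension and the Jordan form are arbitrary, and the cocycle need not be close to a constant. For $C^\infty$ discrete cocycles the condition is also necessary. The same method shows that a $C^1$ conjugation between a $C^\infty$ diffeomorphism of $\T^d$ and a diophantine translation is $C^\infty$.

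\section*{Introduction}

Fix $d,n\geq 1$ and write $\T^d=\R^d/\Z^d$. A rationally independent vector $\omega\in\R^d$ and a $C^\infty$ map $F:\T^d\to gl(n,\C)$ define a continuous-time cocycle $X$ through
\begin{equation}\label{ode}
\frac{d}{dt}X^t(\theta)=F(\theta+t\omega)X^t(\theta),\qquad X^0(\theta)=I.
\end{equation}

\Def For $r\in\{0,\infty\}$, the cocycle $X$ is $C^r$-reducible to $B\in gl(n,\C)$ if some $Z\in C^r(\T^d,GL(n,\C))$, called a conjugation, satisfies
$$X^t(\theta)=Z(\theta+t\omega)e^{tB}Z(\theta)^{-1}\qquad\text{for all }t,\theta.$$
The pair $(\omega,B)$ is diophantine if there are $\gamma,\tau>0$ such that, for all eigenvalues $\mu,\mu'$ of $B$ (possibly equal) and all $m\in\Z^d$, the number $|\mu-\mu'-2i\pi\langle m,\omega\rangle|$ is either $0$ or at least $\gamma(1+|m|)^{-\tau}$.

\bigskip
The problem of differentiable rigidity asks whether, for a diophantine pair, $C^0$-reducibility implies $C^\infty$-reducibility. We answer it for every $d$ and $n$.

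\begin{thm}\label{flow} Suppose that the cocycle (\ref{ode}) is $C^0$-reducible to $B$ and that $(\omega,B)$ is diophantine. Then the conjugation is $C^\infty$. It is analytic if $F$ is analytic.
\end{thm}

This will be deduced from the corresponding statement in discrete time.

\Def The discrete cocycle over $\omega\in\R^d$ generated by $A\in C^\infty(\T^d,GL(n,\C))$ is $X^k(\theta)=A(\theta+(k-1)\omega)\cdots A(\theta)$, with $X^0=I$. It is $C^r$-reducible to $M\in GL(n,\C)$ if some $Z\in C^r(\T^d,GL(n,\C))$ satisfies
\begin{equation}\label{red}
A(\theta)=Z(\theta+\omega)MZ(\theta)^{-1}.
\end{equation}
The pair $(\omega,M)$ is diophantine if $(\omega,1)$ is rationally independent and there are $\gamma,\tau>0$ such that, for all eigenvalues $\lambda,\lambda'$ of $M$ (possibly equal) and all $m\in\Z^d$, the number $|\lambda-\lambda'e^{2i\pi\langle m,\omega\rangle}|$ is either $0$ or at least $\gamma(1+|m|)^{-\tau}$.

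\rem Almost every pair is diophantine. Exact resonances and Jordan blocks are allowed. The case $\lambda=\lambda'$ is the usual diophantine condition on $\omega$.

\begin{thm}\label{disc} Let $(\omega,1)$ be rationally independent and let $M\in GL(n,\C)$.
\begin{enumerate}
\item If $(\omega,M)$ is diophantine, $A$ is $C^\infty$ (resp. analytic) and $Z$ is a continuous solution of (\ref{red}), then $Z$ is $C^\infty$ (resp. analytic).
\item If $(\omega,M)$ is not diophantine, there is a $C^\infty$ cocycle over $\omega$ which is $C^0$-reducible to $M$ and is not $C^\infty$-reducible to any constant.
\end{enumerate}
\end{thm}

Without any arithmetic assumption, one still obtains almost reducibility.

\begin{thm}\label{almost} Let $\omega\in\R^d$ be arbitrary. If a $C^\infty$ discrete cocycle is $C^0$-reducible to $M$, there are $C^\infty$ maps $Z_j:\T^d\to GL(n,\C)$ such that $Z_j(\cdot+\omega)^{-1}AZ_j$ converges in the $C^\infty$ topology to the semisimple part of $M$.
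\end{thm}

The method also has a nonlinear form.

\begin{thm}\label{diffeo} Assume that $\dist(\langle m,\omega\rangle,\Z)\geq\gamma|m|^{-\tau}$ for all $m\in\Z^d\setminus\{0\}$. Let $f$ be a $C^\infty$ diffeomorphism of $\T^d$ and $h$ a $C^1$ diffeomorphism with $h\circ f=h+\omega$. Then $h$ is $C^\infty$.
\end{thm}

For discrete cocycles with one frequency, differentiable rigidity was proved by R.~Krikorian \cite{Kr} in $SL(2,\R)$, for a set of frequencies of full measure. This was extended by A.~Avila and R.~Krikorian \cite{AK} and by B.~Fayad and R.~Krikorian \cite{FK}. These works rest on the renormalization given by the continued fraction of $\omega$.

For compact groups, X.~Hou and J.~You \cite{HY}, X.~Hou and G.~Popov \cite{HP} and N.~Karaliolios \cite{Ka} obtained rigidity in the analytic, Gevrey and $C^\infty$ classes, even for measurable conjugations. With several frequencies, their results require the cocycle to be close to a constant. R.~Johnson and G.~Sell \cite{JS} proved reducibility in any number of frequencies under a full spectrum assumption, which separates the real parts of all the exponents.

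As far as we know, the global problem with several frequencies was open, even in $SU(2)$ and in $SL(2,\R)$. Theorems \ref{flow} and \ref{disc} settle it for continuous conjugations. We do not treat measurable ones.

For $d=1$, theorem \ref{diffeo} is contained in the theorem of M.~Herman and J.-C.~Yoccoz \cite{He,Yo}. For $d\geq 2$, the local conjugation theorem (see the appendix of \cite{He}) applies once $h$ has a number of derivatives which grows with $\tau$. Here one derivative is enough.

Our starting point is the method by which C.~Chavaudret \cite{Ch} passes from a conjugation in $GL(n,\C)$ to a conjugation in a smaller group. She splits $\C^n$ into Jordan subbundles and multiplies their bases by characters until the exponents are non-resonant. A Fourier expansion then shows that invariant matrix functions are constant, and $Z(\theta)Z(0)^{-1}$ has the required structure. In \cite{Ch} the regularity of $Z$ is preserved. We apply these steps to approximate Jordan bases in order to improve it. The use of averages and interpolation inequalities in conjugation problems goes back to \cite{He,Yo}.

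\bigskip
\noindent\textbf{Sketch of the proof}

\bigskip
The main estimate is $\|X^k\|_{C^s}\leq C_sk^\kappa$, where the eigenvalues of $M$ have modulus $1$ and $\kappa$ \emph{does not depend on $s$}. To see where it comes from, suppose that $M$ is unitary. After conjugating by a smooth approximation of $Z$, every $X^k$ is $\delta$-close to the constant $M^k$. Differentiate $X^{2k}=X^k(\cdot+k\omega)X^k$ exactly $s$ times. Two terms contain a derivative of order $s$, and by interpolation all the others carry a factor $\delta$. So doubling the time multiplies the derivatives of order $s$ by at most $2+C_s\delta$, and we may choose $\delta$ after $s$.

Jordan blocks make $X^k$ unbounded. We then use a different smooth basis $Z_T$ at each time scale $T=2^j$, obtained by averaging a smooth approximation of the generator of each Jordan subbundle.

The matrix $Z_T^{-1}Z_{2T}$ is almost invariant, and all its derivatives are bounded by a fixed power of $T$. When the exponents are non-resonant and diophantine, its Fourier expansion shows that it is almost constant. It follows that $Z_T(\theta)Z_T(0)^{-1}$ converges in the $C^\infty$ topology to a conjugation.

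\bigskip
\noindent\textbf{Notations}

\bigskip
Matrices carry the operator norm. For a function $G$ on $\T^d$, $\|G\|$ is the sup norm, $\hat G(m)$ are the Fourier coefficients, and
$$[G]_s=\max_{|\beta|=s}\|\partial^\beta G\|,\quad \|G\|_s=\max_{j\leq s}[G]_j,\quad \osc G=\sup_{\theta,\theta'}|G(\theta)-G(\theta')|.$$
Smooth means $C^\infty$. The letter $T$ always denotes a power of $2$. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of $T$, of the time $k$ and of the Fourier index $m$. This constant may depend on the order of differentiation.

For vector or matrix functions we put $\sigma G=G(\cdot-\omega)$ and $UG=\sigma(AG)$. Then
$$U^kG=\sigma^k(X^kG),\qquad U^k(GH)=(U^kG)\,\sigma^kH,$$
and (\ref{red}) reads $UZ=ZM$.

\section{Growth of the derivatives}\label{growthsec}

In this section $A$ is smooth, $Z$ is a continuous solution of (\ref{red}), and $\omega$ is arbitrary.

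\subsection{Preliminary lemmas}

We use the Landau--Kolmogorov inequality, applied to $G-G(0)$:
\begin{equation}\label{LK}
[G]_j\leq C_s(\osc G)^{1-j/s}[G]_s^{j/s},\qquad 1\leq j\leq s.
\end{equation}

\begin{lem}\label{tame} Let $s\geq 1$.
\begin{enumerate}
\item Let $\Phi$ be a smooth map between finite-dimensional normed spaces, defined near a compact set $\mathcal K$, and let $K=\sup_{\mathcal K}|D\Phi|$. There is $C_s$ such that every smooth $G:\T^d\to\mathcal K$ satisfies
$$[\Phi\circ G]_s\leq (K+C_s\osc G)[G]_s.$$
\item For smooth matrix functions $G,H$,
$$[GH]_s\leq(\|H\|+C_s\osc H)[G]_s+C_s\|G\|[H]_s.$$
\end{enumerate}
\end{lem}

\dem 1. If $|\beta|=s$, then $\partial^\beta(\Phi\circ G)$ is the sum of $D\Phi(G)\partial^\beta G$ and of terms $D^j\Phi(G)(\partial^{\beta_1}G,\dots,\partial^{\beta_j}G)$ with $j\geq2$, $|\beta_i|\geq1$ and $\sum|\beta_i|=s$. By (\ref{LK}), such a term is at most $C_s(\osc G)^{j-1}[G]_s$. Moreover $\osc G\leq\operatorname{diam}\mathcal K$.

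2. Use the Leibniz formula. For $0<j<s$, (\ref{LK}) gives
$$[G]_j[H]_{s-j}\leq C_s\big([G]_s\osc H\big)^{j/s}\big(\|G\|[H]_s\big)^{1-j/s},$$
which is at most $C_s([G]_s\osc H+\|G\|[H]_s)$. $\Box$

\begin{lem}\label{unique} Let $(\omega,1)$ be rationally independent. If the cocycle is $C^\infty$-reducible to some constant, then $Z$ is smooth.
\end{lem}

\dem Let $V$ be smooth and invertible with $UV=VM'$. Then $G=Z^{-1}V$ satisfies $M\sigma G=GM'$, so
$$e^{-2i\pi\langle m,\omega\rangle}M\hat G(m)=\hat G(m)M'.$$
If $\hat G(m)\neq0$, the matrices $e^{-2i\pi\langle m,\omega\rangle}M$ and $M'$ have a common eigenvalue. This happens for finitely many $m$ only. So $G$ is a trigonometric polynomial and $Z=VG^{-1}$ is smooth. $\Box$

\subsection{Separation of the moduli}\label{moduli}

The next lemma is the known smoothness of spectral subbundles (see \cite{JS}). We include a proof.

\begin{lem}\label{proj} Let $\Pi$ be the spectral projection of $M$ associated with all the eigenvalues of a given modulus. Then $Z\Pi Z^{-1}$ is smooth.
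\end{lem}

\dem Let $\rho>0$ be different from the moduli of the eigenvalues. On $C^0(\T^d,\C^n)$, the operator $U$ is conjugate to $M\sigma$. Hence $U-\zeta$ is invertible for $|\zeta|=\rho$, and the Riesz projection $\frac1{2i\pi}\oint_{|\zeta|=\rho}(\zeta-U)^{-1}d\zeta$ is the multiplication by $Z\Pi_\rho Z^{-1}$, where $\Pi_\rho$ corresponds to the eigenvalues of modulus less than $\rho$.

Let $(U-\zeta)f=g$ with $g\in C^1$. Take difference quotients in this equation and apply $(U-\zeta)^{-1}$. The difference quotients of $f$ are seen to converge uniformly, so $f\in C^1$ and
$$(U-\zeta)\partial_jf=\partial_jg-\sigma\big((\partial_jA)f\big).$$
By induction, $U-\zeta$ is invertible on every $C^s$. Thus the Riesz projection maps constant vectors to smooth functions, and $Z\Pi_\rho Z^{-1}$ is smooth. Finally, $\Pi$ is a difference of two projections $\Pi_\rho$. $\Box$

\bigskip
Let $\Pi_1,\Pi_2,\dots$ be these projections and let $Z'$ be a smooth map uniformly close to $Z$. Then $Z''=\sum_j(Z\Pi_jZ^{-1})Z'\Pi_j$ is smooth and invertible, and $Z^{-1}Z''$ is block diagonal. So $Z''$ conjugates $A$ to a smooth block diagonal cocycle. Each block is $C^0$-reducible to the corresponding block of $M$, by the corresponding block of $(Z'')^{-1}Z$. We divide each block by the modulus of its eigenvalues.

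Therefore, to prove theorem \ref{almost} and the smooth case of theorem \ref{disc}.1, we may assume that \emph{all eigenvalues of $M$ have modulus $1$}. This assumption is in force until the end of section \ref{main}.

\subsection{Approximate Jordan bases}\label{approx}

After multiplying $Z$ on the right by a constant, we have $M=S(I+N)$ in the following form. The standard basis of $\C^n$ is indexed as $e_{b,i}$, where $b$ labels a Jordan block of size $n_b$ and $0\leq i<n_b$, and
$$Se_{b,i}=\lambda_be_{b,i},\qquad Ne_{b,i}=e_{b,i+1},\qquad e_{b,n_b}=0.$$
Put $U_b=\lambda_b^{-1}U$. The columns $Ze_{b,i}=(U_b-1)^iZe_{b,0}$ form a Jordan basis of a Jordan subbundle, in the terminology of \cite{Ch}. Define $D_Te_{b,i}=T^ie_{b,i}$, so that
$$D_T^{-1}MD_T=S(I+N/T).$$

Fix an integer $p\geq n$ and $0<\delta\leq1$. For each $b$, choose a smooth $f_b:\T^d\to\C^n$ with $\|Z^{-1}f_b-e_{b,0}\|\leq\delta$. Let $a_T(x)=(1+x+\dots+x^{T-1})/T$.

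\Def The approximate Jordan basis at scale $T$ is the smooth matrix function $Z_T$ with columns
\begin{equation}\label{ZT}
Z_Te_{b,i}=T^i(U_b-1)^ia_T(U_b)^pf_b=(U_b^T-1)^ia_T(U_b)^{p-i}f_b.
\end{equation}
We define the continuous matrix function $W_T$ by $Z_T=ZD_TW_T$.

\begin{lem}\label{basis} There are $\delta_0,C_0>0$, depending only on $n$ and $p$, such that the following holds for $\delta\leq\delta_0$ and all $T$.
\begin{enumerate}
\item $W_T$ is invertible, $\|W_T^{\pm1}\|\leq C_0$ and $\osc W_T\leq C_0\delta$.
\item Let $LG=(I+N/T)S(\sigma G)S^{-1}$. Then $\|(L-1)^jW_T\|\leq C_0T^{-j}$ for $0\leq j\leq p-n$.
\item For each $s$, $\|Z_T^{-1}\|_s\lesssim(1+\|Z_T\|_s)^{2n}$.
\end{enumerate}
\end{lem}

\dem We have $U_b(ZD_Tw)=ZD_TL_bw$ with $L_b=\lambda_b^{-1}S(I+N/T)\sigma$. Since $S$ is unitary and $|N|\leq1$, the operators $L_b^k$ have norm at most $e$ on $C^0$ for $0\leq k\leq T$.

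Write $f_b=ZD_Tw_b$. Since $D_T$ fixes $e_{b,0}$ and $|D_T^{-1}|\leq1$, we have $\|w_b-e_{b,0}\|\leq\delta$. By (\ref{ZT}), for $i+j\leq p$,
\begin{equation}\label{col}
T^j(L_b-1)^jW_Te_{b,i}=(L_b^T-1)^{i+j}a_T(L_b)^{p-i-j}w_b.
\end{equation}
The operator on the right has norm at most $(1+e)^p$. As $L$ acts on the column of index $(b,i)$ by $L_b$, this proves 2.

On constant vectors of the block $b$, $L_b$ equals $I+N/T$. So if $j=0$ and $w_b$ is replaced by $e_{b,0}$, the right side of (\ref{col}) becomes $P_Te_{b,i}$, where $P_T=a_T(I+N/T)^p$. Hence $\|W_T-P_T\|\leq n(1+e)^p\delta$. The constant matrix $P_T$ is unipotent and has norm at most $e^p$, so its inverse is bounded in terms of $n$ and $p$. This proves 1.

The function $\varphi_T=\det Z_T/\det D_T=\det Z\det W_T$ is smooth, and takes its values in a compact subset of $\C\setminus\{0\}$ independent of $T$. Since $\det D_T\geq1$, lemma \ref{tame}.1 gives $\|1/\varphi_T\|_s\lesssim1+\|\varphi_T\|_s\lesssim(1+\|Z_T\|_s)^n$. Cramer's rule gives 3. $\Box$

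\bigskip
From now on $\delta\leq\delta_0$. For $0\leq k\leq T$, consider the smooth functions
$$Y_T=Z_T^{-1}Z_{2T},\qquad E_{T,k}=Z_T^{-1}U^kZ_T.$$
They can also be written as
\begin{equation}\label{YE}
Y_T=W_T^{-1}D_2W_{2T},\qquad E_{T,k}=W_T^{-1}S^k(I+N/T)^k\sigma^kW_T.
\end{equation}
By lemma \ref{basis}.1 there is $C_1$, depending only on $n$ and $p$, such that
\begin{equation}\label{C0}
\|Y_T^{\pm1}\|,\ \|E_{T,k}^{\pm1}\|\leq C_1,\qquad \osc Y_T,\ \osc E_{T,k}\leq C_1\delta.
\end{equation}

\begin{lem}\label{rec} Put $E=E_{T,T}$. Then
\begin{equation}\label{recY}
Y_T=2^{-p}\sum_{j=0}^p\binom pj E\,(\sigma^TE)\cdots(\sigma^{(j-1)T}E)\,S^{-jT}D_2,
\end{equation}
where the empty product is $I$. If $k=k_1+k_2$ with $0\leq k_1,k_2\leq T$, then
\begin{equation}\label{recE}
E_{2T,k}=Y_T^{-1}E_{T,k_1}(\sigma^{k_1}E_{T,k_2})(\sigma^kY_T).
\end{equation}
\end{lem}

\dem Since $a_{2T}(x)=a_T(x)(1+x^T)/2$, formula (\ref{ZT}) gives
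$$Z_{2T}e_{b,i}=2^i\Big(\frac{1+U_b^T}2\Big)^pZ_Te_{b,i}.$$
Thus $Z_{2T}=2^{-p}\sum_j\binom pj(U^{jT}Z_T)S^{-jT}D_2$. Both formulas now follow from $U^k(Z_TH)=Z_TE_{T,k}\,\sigma^kH$, which holds for $0\leq k\leq T$. $\Box$

\subsection{Main estimate}

\begin{prop}\label{growth} There is $\kappa$, depending only on $n$, such that for every $s$,
$$\|X^k\|_s\lesssim k^\kappa\qquad(k\geq1).$$
\end{prop}

\dem Take $p=n$, fix $s\geq1$ and put $\mu_T=\max_{0\leq k\leq T}[E_{T,k}]_s$.

The right side of (\ref{recY}) is a fixed polynomial in the translates of $E$ and in the constant unitary matrix $S^{-T}$. The right side of (\ref{recE}) is a fixed smooth function of four invertible matrices. By (\ref{C0}), in both cases the arguments stay in a compact set which depends only on $n$, and their oscillation is at most $C_1\delta$.

We apply lemma \ref{tame}.1 to (\ref{recY}) and then to (\ref{recE}). This gives a constant $K\geq C_1+1$, \emph{depending only on $n$}, such that if $\delta$ is small enough in terms of $n$, $d$ and $s$, then
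$$[Y_T]_s\leq K\mu_T,\qquad \mu_{2T}\leq K\mu_T\qquad\text{for all }T.$$
With $\nu=\log_2K$, we obtain $\mu_T\lesssim T^\nu$ and $[Y_T]_s\lesssim T^\nu$.

Next, $Z_{2T}=Z_TY_T$ and $\|Z_T\|\lesssim T^{n-1}$. If $\delta$ was chosen small enough, lemma \ref{tame}.2 and (\ref{C0}) give
$$[Z_{2T}]_s\leq K[Z_T]_s+CT^{n-1+\nu}$$
with $C$ independent of $T$. Hence $[Z_T]_s\lesssim T^{n+\nu}$. By (\ref{LK}) and lemma \ref{basis}.3,
$$\|E_{T,k}\|_s\lesssim T^\nu,\qquad\|Z_T\|_s\lesssim T^{n+\nu},\qquad\|Z_T^{-1}\|_s\lesssim T^{2n(n+\nu)}.$$
Given $k\geq1$, choose $T$ with $k\leq T<2k$. Since $\sigma^kX^k=Z_TE_{T,k}(\sigma^kZ_T)^{-1}$, the estimate holds with $\kappa=(2n+2)(n+\nu)$. $\Box$

\bigskip
In this proof the approximate basis depends on $s$, but the conclusion concerns $X$ alone. We can therefore apply it to one fixed family of bases, for all $s$ at once.

\begin{cor}\label{poly} There is $\kappa_1$, depending only on $n$, with the following property. For any $p\geq n$, any $\delta\leq\delta_0$ and any choice of the $f_b$, one has for every $s$
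$$\|Z_T\|_s,\ \|Z_T^{-1}\|_s,\ \|Y_T\|_s,\ \|E_{T,1}\|_s\lesssim T^{\kappa_1}.$$
\end{cor}

\dem The polynomial $(x^T-1)^ia_T(x)^{p-i}$ has degree at most $pT$, and the absolute values of its coefficients add up to at most $2^n$. So (\ref{ZT}) and proposition \ref{growth} give $\|Z_T\|_s\lesssim T^\kappa$. By lemma \ref{basis}.3, we may take $\kappa_1=(2n+1)\kappa$. $\Box$

\section{Regularity of the conjugation}

\subsection{Almost reducibility}

Take $p=n+1$ and $\delta=\delta_0$. By (\ref{YE}), $E_{T,1}=W_T^{-1}(LW_T)S$. Lemma \ref{basis} then gives $\|E_{T,1}-S\|\lesssim T^{-1}$. Corollary \ref{poly} and (\ref{LK}) imply, for $s\geq r$,
$$\|E_{T,1}-S\|_r\lesssim T^{-1+(1+\kappa_1)r/s}.$$
For fixed $r$, this tends to $0$ if $s$ is large. Since $E_{T,1}(\theta+\omega)=Z_T(\theta+\omega)^{-1}A(\theta)Z_T(\theta)$, this proves theorem \ref{almost}.

\subsection{Non-resonant exponents}\label{nonres}

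Assume now that $(\omega,M)$ is diophantine. We normalize the exponents as in \cite{Ch}. Multiplying the columns of $Z$ in the block $b$ by $e^{2i\pi\langle m,\theta\rangle}$ replaces $\lambda_b$ by $\lambda_be^{-2i\pi\langle m,\omega\rangle}$. This changes neither the regularity of $Z$ nor the fact that the pair is diophantine. So we can arrange that two eigenvalues which are congruent modulo $e^{2i\pi\langle\Z^d,\omega\rangle}$ are equal. Then, for a new $\gamma>0$,
\begin{equation}\label{NR}
\big|\lambda_b\lambda_{b'}^{-1}-e^{2i\pi\langle m,\omega\rangle}\big|\geq\gamma(1+|m|)^{-\tau}\qquad\text{for all }b,b'\text{ and all }m\neq0.
\end{equation}
We construct the bases $Z_T$ after this normalization.

\begin{lem}\label{const} Let $q=p-n$, and let $G_T$ be either $Y_T$ or $E_{T,1}$. For every $r$,
$$\|G_T-G_T(0)\|_r\lesssim T^{(\kappa_1-q)/2}.$$
\end{lem}

\dem The map $\Sigma G=S(\sigma G)S^{-1}$ is an isometric automorphism of the algebra of continuous matrix functions. Put $\Delta=\Sigma-1$. Call a family $(H_T)$ slow if $\|\Delta^jH_T\|\lesssim T^{-j}$ for $0\leq j\leq q$.

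Left multiplication by $N$ commutes with $\Sigma$, and $L=(I+N/T)\Sigma$. Therefore
$$\Delta=(I+N/T)^{-1}\big((L-1)-N/T\big),$$
where all the operators commute. By lemma \ref{basis}.2, the family $(W_T)$ is slow, and so is $(W_{2T})$. The identities
$$\Delta(GH)=(\Delta G)(\Sigma H)+G\,\Delta H,\qquad\Delta(G^{-1})=-G^{-1}(\Delta G)\,\Sigma(G^{-1})$$
show, by induction on $j$, that products of slow families are slow, and that the inverse of a slow family is slow if it is bounded. The constants $D_2$, $S$ and $I+N/T$ commute with $S$, so $\Delta$ annihilates them. Hence $Y_T=W_T^{-1}D_2W_{2T}$ and $E_{T,1}=W_T^{-1}(I+N/T)(\Sigma W_T)S$ are slow.

On the $m$-th Fourier coefficient of an entry in position $((b,i),(b',i'))$, the operator $\Delta$ is the multiplication by $\lambda_b\lambda_{b'}^{-1}e^{-2i\pi\langle m,\omega\rangle}-1$. By (\ref{NR}) and corollary \ref{poly}, for $m\neq0$ and every $s$,
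$$|\hat G_T(m)|\lesssim T^{-q}|m|^{\tau q}\qquad\text{and}\qquad|\hat G_T(m)|\lesssim T^{\kappa_1}|m|^{-s}.$$
Their geometric mean is $T^{(\kappa_1-q)/2}|m|^{(\tau q-s)/2}$. It remains to take $s>\tau q+2(r+d)$ and to sum the Fourier series. $\Box$

\subsection{Main result}\label{main}

\begin{prop}\label{smooth} If $(\omega,M)$ is diophantine, then $Z$ is smooth.
\end{prop}

\dem Since $\kappa_1$ does not depend on $p$, we can choose $p$ so that $q=p-n\geq5\kappa_1+2$. We then take $\delta=\delta_0$. Put
$$V_T(\theta)=Z_T(\theta)Z_T(0)^{-1}.$$
We have
$$V_{2T}-V_T=Z_T\,\big(Y_T-Y_T(0)\big)\,Z_{2T}(0)^{-1}.$$
By corollary \ref{poly} and lemma \ref{const}, for every $r$,
$$\|V_{2T}-V_T\|_r\lesssim T^{2\kappa_1+(\kappa_1-q)/2}\leq T^{-1}.$$
So $V_T$ converges in the $C^\infty$ topology to a smooth map $V$. This map is invertible, because
$$\det V_T(\theta)=\frac{\det Z(\theta)\det W_T(\theta)}{\det Z(0)\det W_T(0)}$$
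is bounded away from $0$. Moreover $V_T^{-1}UV_T=Z_T(0)E_{T,1}Z_T(0)^{-1}$, and the same estimates show that the oscillation of this function is $\lesssim T^{-1}$. In the limit, $V^{-1}UV$ is constant. Thus the cocycle is $C^\infty$-reducible, and $Z$ is smooth by lemma \ref{unique}. $\Box$

\bigskip
Together with section \ref{moduli}, this proves the smooth case of theorem \ref{disc}.1.

\subsection{Analytic cocycles}

The eigenvalues of $M$ may again have arbitrary moduli. The passage from $C^\infty$ to analytic is a local matter, which we treat by the classical device of a counterterm depending holomorphically on a parameter.

We use the Nash--Moser theorem in the form given by R.~Hamilton \cite[theorem III.1.1.1]{Ha}. Let $\Phi$ be a smooth tame map from an open subset of a tame Fr\'echet space to another such space. If $D\Phi$ is bijective at every point and the family of inverses is smooth tame, then $\Phi$ is locally invertible, with smooth tame inverse.

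\begin{prop}\label{analytic} If $(\omega,M)$ is diophantine, $A$ is analytic and $Z$ is smooth, then $Z$ is analytic.
\end{prop}

\dem The normalization of section \ref{nonres} does not use the moduli, so we may assume (\ref{NR}). In $gl(n,\C)$, let $\mathfrak k$ and $\mathfrak r$ be the kernel and the range of $\zeta\mapsto\zeta-M\zeta M^{-1}$. Choose complex linear complements $\mathfrak p$ of $\mathfrak k$ and $\mathfrak c$ of $\mathfrak r$. Put
$$\mathcal E=C^\infty(\T^d,gl(n,\C)),\qquad\mathcal E_0=\{\xi\in\mathcal E:\hat\xi(0)\in\mathfrak p\}.$$
Consider the operator $\mathcal D\zeta=\zeta(\cdot+\omega)-M\zeta M^{-1}$. By (\ref{NR}) and Cramer's rule, it is invertible on each Fourier mode $m\neq0$, with an inverse bounded by a fixed power of $|m|$. So its kernel is $\mathfrak k$, and it is a tame isomorphism from $\mathcal E_0$ onto $\{g\in\mathcal E:\hat g(0)\in\mathfrak r\}$.

For $\xi\in\mathcal E_0$ with $\|\xi\|$ small and $c\in\mathfrak c$, put $H=I+\xi$ and
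$$\Phi(\xi,c)=H(\cdot+\omega)MH^{-1}+cM.$$
This is a smooth tame map with $\Phi(0,0)=M$. With $\zeta=H^{-1}\dot\xi$, the equation $D\Phi(\xi,c)(\dot\xi,\dot c)=g$ becomes
$$\mathcal D\zeta=H(\cdot+\omega)^{-1}(g-\dot cM)HM^{-1}.$$
Exactly one $\dot c\in\mathfrak c$ makes the mean of the right side belong to $\mathfrak r$. Then $\zeta$ is determined modulo $\mathfrak k$, and exactly one choice gives $H\zeta\in\mathcal E_0$. Indeed, both conditions are finite-dimensional linear systems, which are invertible for $H=I$ and hence for $\|\xi\|$ small. The solution is obtained from $(\xi,g)$ by products, inverses, means and $\mathcal D^{-1}$, so it is smooth tame. Thus $\Phi$ has a smooth local inverse near $M$. The differential of this inverse is $\C$-linear, as is that of $\Phi$.

For small $y\in\C^d$, let $A_y=Z(\cdot+\omega)^{-1}A(\cdot+y)Z$. This is a holomorphic family in $\mathcal E$ with $A_0=M$. Hence $(\xi_y,c_y)=\Phi^{-1}(A_y)$ is holomorphic in $y$.

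For real $y$, we have $A_y=G_y(\cdot+\omega)MG_y^{-1}$ with $G_y=Z^{-1}Z(\cdot+y)$. If $y$ is small, there is a unique $k_y\in\mathfrak k$ with $G_yk_y-I\in\mathcal E_0$, and $G_yk_y\to I$ in $\mathcal E$ as $y\to0$. As $k_y$ commutes with $M$, we get $\Phi(G_yk_y-I,0)=A_y$. By local injectivity,
$$Z(\theta+y)k_y=Z(\theta)(I+\xi_y(\theta)).$$
The right side and its $\theta$-derivatives are analytic in $y$. Taking the logarithmic derivative in $\theta_j$ at $\theta=0$ eliminates $k_y$, and shows that $(\partial_jZ)(y)Z(y)^{-1}$ is analytic near $y=0$. So $Z$ solves a linear differential system with analytic coefficients, and is analytic near $0$. The origin can be replaced by any point of $\T^d$. $\Box$

\subsection{Necessity of the diophantine condition}

Suppose that $(\omega,1)$ is rationally independent and that $(\omega,M)$ is not diophantine. Then there are eigenvalues $\lambda,\lambda'$ and distinct $m_j\in\Z^d$ with $|m_j|\geq2^j$ and
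$$|\lambda-\lambda'e^{2i\pi\langle m_j,\omega\rangle}|\leq|m_j|^{-j}.$$
The function $g=\sum_{j\geq1}j^{-2}e^{2i\pi\langle m_j,\theta\rangle}$ is continuous but not smooth, whereas $\lambda'g(\cdot+\omega)-\lambda g$ is smooth.

If $\lambda=\lambda'$, take $Z=e^gI$. Then (\ref{red}) defines the smooth map $A=e^{g(\cdot+\omega)-g}M$.

If $\lambda\neq\lambda'$, choose a non-zero column $v$ and a non-zero row $\ell$ with $Mv=\lambda v$ and $\ell M=\lambda'\ell$. Then $\ell v=0$. Taking $Z=I+g\,v\ell$, we obtain the smooth map
$$A=M+\big(\lambda'g(\cdot+\omega)-\lambda g\big)v\ell.$$

In both cases $Z$ is not smooth, so by lemma \ref{unique} the cocycle is not $C^\infty$-reducible. This completes the proof of theorem \ref{disc}.

\section{Continuous-time cocycles}

\begin{lem}\label{sample} If $(\omega,B)$ is diophantine in the continuous-time sense, then $(t\omega,e^{tB})$ is diophantine in the discrete sense for almost every $t\in[1,2]$.
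\end{lem}

\dem Only eigenvalues $\mu,\mu'$ with equal real parts need to be considered. For these, put $x_m=(\mu-\mu')/2i\pi-\langle m,\omega\rangle\in\R$. The number $|e^{t\mu}-e^{t\mu'}e^{2i\pi\langle m,t\omega\rangle}|$ is comparable to $\dist(tx_m,\Z)$, and it vanishes if $x_m=0$.

Let $x_m\neq0$ and $\epsilon_m=(1+|m|)^{-\tau-d-1}$. For large $|m|$ we have $\epsilon_m<\min(|x_m|,1/2)$. The inequality $\dist(tx_m,\Z)<\epsilon_m$ then involves a non-zero integer, and forces $|x_m|\geq1/4$. So it holds on a subset of $[1,2]$ of measure $\lesssim\epsilon_m$. By the Borel--Cantelli lemma, almost every $t$ satisfies it for finitely many $m$ only.

We also discard the countably many $t$ for which $tx_m\in\Z$ for some $x_m\neq0$. For $\mu=\mu'$, this makes $(t\omega,1)$ rationally independent. $\Box$

\bigskip
Under the assumptions of theorem \ref{flow}, fix such a $t$. The map $A=X^t$ is smooth, and it is analytic if $F$ is. It satisfies (\ref{red}) with the frequency $t\omega$, the constant $e^{tB}$ and the same $Z$. So theorem \ref{disc}.1 applies, and theorem \ref{flow} is proved.

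\rem The theorems assert that the given conjugation is regular. If it takes its values in a subgroup $G$ of $GL(n,\C)$, one therefore obtains smooth or analytic reducibility in $G$.

\section{Applications}

\subsection{Bloch waves and decay of eigenfunctions}

Let $v\in C^\infty(\T^d,\R)$. Let $\omega$ be as in theorem \ref{diffeo}, and let $\rho\in\R$ satisfy $\dist(2\rho-\langle m,\omega\rangle,\Z)\geq\gamma(1+|m|)^{-\tau}$ for all $m\in\Z^d$.

\begin{cor} Let $E\in\R$ and let $\psi$ be a continuous solution of
\begin{equation}\label{bloch}
e^{2i\pi\rho}\psi(\theta+\omega)+e^{-2i\pi\rho}\psi(\theta-\omega)+v(\theta)\psi(\theta)=E\psi(\theta).
\end{equation}
Then $\psi$ is smooth, and it is analytic if $v$ is. Consequently, every eigenfunction $u\in\ell^1(\Z^d)$ of the operator
$$(\mathcal Hu)(m)=\sum_{m'}\hat v(m-m')u(m')+2\cos\big(2\pi(\rho+\langle m,\omega\rangle)\big)u(m)$$
decays faster than any power, and exponentially if $v$ is analytic.
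\end{cor}

\dem Assume $\psi\not\equiv0$ and put
$$A=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix},\qquad\Psi=\begin{pmatrix}\psi\\e^{-2i\pi\rho}\sigma\psi\end{pmatrix}.$$
Then $A\Psi=e^{2i\pi\rho}\Psi(\cdot+\omega)$, so $\Psi$ vanishes nowhere, by minimality of the translation. The determinant of $Z=(\Psi,\bar\Psi)$ is invariant, hence constant.

If this constant were $0$, we would have $\bar\Psi=c\Psi$ with $c$ continuous, $|c|=1$ and $c(\cdot+\omega)=e^{4i\pi\rho}c$. A non-zero Fourier coefficient of $c$ would contradict the assumption on $\rho$. So $Z$ solves (\ref{red}) with $M=\operatorname{diag}(e^{2i\pi\rho},e^{-2i\pi\rho})$, and theorem \ref{disc}.1 applies.

For the last statement, the eigenvalue is real because $\mathcal H$ is self-adjoint, and $\psi=\sum u(m)e^{2i\pi\langle m,\theta\rangle}$ is a continuous solution of (\ref{bloch}). $\Box$

\bigskip
No assumption is made here on the size of $v$ or on $d$.

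\subsection{Diffeomorphisms of the torus}

We now prove theorem \ref{diffeo}, working with lifts to $\R^d$. We use the following standard estimates (see \cite[appendix A]{Ho}). If $u,w$ are smooth maps with periodic differentials, $w$ is a diffeomorphism, and $Du$, $Dw$, $(Dw)^{-1}$ are bounded by a fixed constant, then
\begin{equation}\label{comp}
\|D(u\circ w)\|_s\lesssim1+\|Du\|_s+\|Dw\|_s,\qquad\|D(w^{-1})\|_s\lesssim1+\|Dw\|_s.
\end{equation}

Let $g$ be a smooth diffeomorphism $C^1$-close to $h$, and replace $(f,h)$ by $(gfg^{-1},hg^{-1})$. The new $h$ is $C^1$-close to the identity. Since $f^k=h^{-1}(h+k\omega)$, we can achieve in this way, for any given $\delta>0$,
\begin{equation}\label{close}
\|Df^k-I\|\leq\delta\qquad\text{for all }k\in\Z.
\end{equation}

\begin{lem}\label{nlgrowth} For every $s$, $\|Df^k\|_s\lesssim k^2$ for $k\geq1$.
\end{lem}

\dem The differentials $Df^k$, $k\in\Z$, are uniformly bounded. So by (\ref{comp}), for a given $s\geq1$, the estimate is invariant under a smooth conjugation of $f$. We may thus assume (\ref{close}) with $\delta$ small in terms of $s$.

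Put $\mu_T=\max_{0\leq k\leq T}[Df^k]_s$. For $0\leq k,l\leq T$, differentiate $s$ times the identity $Df^{k+l}=(Df^k\circ f^l)Df^l$. Every term is a product of derivatives of $Df^k$, evaluated at $f^l$, and of derivatives of $Df^l$. The orders of these derivatives add up to $s$.

The terms containing a derivative of order $s$ of $Df^k$ contribute at most $(1+C_s\delta)\mu_T$ in total, by (\ref{close}). The term in which all the derivatives fall on the last factor is at most $(1+\delta)\mu_T$. Every other term has at least two factors of positive order, so it is at most $C_s\delta\mu_T$ by (\ref{LK}) and (\ref{close}). Hence
$$\mu_{2T}\leq(2+C_s\delta)\mu_T\leq4\mu_T,$$
which gives the result. $\Box$

\bigskip
We now fix a conjugate of $f$ satisfying (\ref{close}) with $\delta=1/2$, and form Herman's averages
$$h_T=\frac1T\sum_{k=0}^{T-1}(f^k-k\omega).$$
As $\|Dh_T-I\|\leq1/2$, these are smooth diffeomorphisms of $\T^d$. By lemma \ref{nlgrowth}, $\|Dh_T\|_s\lesssim T^2$ for every $s$.

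With the periodic function $\chi=h^{-1}-\mathrm{id}$, we have $f^k-k\omega=h+\chi(h+k\omega)$. By unique ergodicity, $h_T$ converges uniformly to $h+\hat\chi(0)$. The same formula gives
$$h_T\circ f=h_T+\omega+\epsilon_T,\qquad\epsilon_T=\frac{f^T-T\omega-\mathrm{id}}T,\qquad\|\epsilon_T\|\lesssim T^{-1}.$$

Let $u_T=(h_{2T}-h_T)\circ h_T^{-1}$. This function is periodic, $\|Du_T\|\leq2$, and $\|Du_T\|_s\lesssim T^2$ by (\ref{comp}). Composing $u_T\circ h_T=h_{2T}-h_T$ with $f$, we find
$$u_T(h_T+\omega+\epsilon_T)=u_T(h_T)+\epsilon_{2T}-\epsilon_T.$$
Therefore $\|u_T(\cdot+\omega)-u_T\|\lesssim T^{-1}$. For $m\neq0$ and every $s$, it follows that
$$|\hat u_T(m)|\lesssim\min\big(T^{-1}|m|^\tau,\ T^2|m|^{-s}\big)\leq T^{-1/4}|m|^{(3\tau-s)/4}.$$
Taking $s$ large gives $\|Du_T\|\lesssim T^{-1/4}$, and so $\|Dh_{2T}-Dh_T\|\lesssim T^{-1/4}$.

We interpolate this with $\|Dh_{2T}-Dh_T\|_s\lesssim T^2$, where $s$ is large compared to $r$. We obtain $\|Dh_{2T}-Dh_T\|_r\lesssim T^{-1/8}$ for every $r$. So $h_T$ converges in the $C^\infty$ topology and $h$ is smooth. This proves theorem \ref{diffeo}.

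\subsection{Is a measurable conjugation enough?}

The continuity of $Z$ enters through the choice of the $f_b$, which makes the oscillations in (\ref{C0}) small. If $Z$ is only measurable, the approximation holds outside a set of small measure, and lemma \ref{tame} no longer gives a bound independent of $s$. For the same reason, the proof of theorem \ref{diffeo} does not cover a conjugation $h$ which is only a homeomorphism.

\bigskip
\noindent\textbf{Question:} Let $d\geq2$, and let a smooth $U(n)$-valued cocycle be measurably conjugate to a constant $M$, with $(\omega,M)$ diophantine. Must the conjugation agree almost everywhere with a continuous map? By theorem \ref{disc}, a positive answer would extend the measurable rigidity of \cite{HY,HP,Ka} to cocycles far from constants.

\begin{thebibliography}{99}

\bibitem[AK]{AK} A.~Avila, R.~Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006).

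\bibitem[Ch]{Ch} C.~Chavaudret, \emph{Reducibility of quasiperiodic cocycles in linear Lie groups}, arXiv:0810.0651.

\bibitem[FK]{FK} B.~Fayad, R.~Krikorian, \emph{Rigidity results for quasiperiodic $SL(2,\R)$-cocycles}, J. Mod. Dyn. 3 (2009).

\bibitem[Ha]{Ha} R.~Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem[He]{He} M.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem[H\"o]{Ho} L.~H\"ormander, \emph{The boundary problems of physical geodesy}, Arch. Rational Mech. Anal. 62 (1976).

\bibitem[HP]{HP} X.~Hou, G.~Popov, \emph{Rigidity of the reducibility of Gevrey quasi-periodic cocycles on $U(n)$}, Bull. Soc. Math. France 144 (2016).

\bibitem[HY]{HY} X.~Hou, J.~You, \emph{Local rigidity of reducibility of analytic quasi-periodic cocycles on $U(n)$}, Discrete Contin. Dyn. Syst. 24 (2009).

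\bibitem[JS]{JS} R.~Johnson, G.~Sell, \emph{Smoothness of spectral subbundles and reducibility of quasi-periodic linear differential systems}, J. Differential Equations 41 (1981).

\bibitem[Ka]{Ka} N.~Karaliolios, \emph{Differentiable rigidity for quasiperiodic cocycles in compact Lie groups}, J. Mod. Dyn. 11 (2017); arXiv:1407.4799.

\bibitem[Kr]{Kr} R.~Krikorian, \emph{Reducibility, differentiable rigidity and Lyapunov exponents for quasi-periodic cocycles on $\T\times SL(2,\R)$}, arXiv:math/0402333.

\bibitem[Yo]{Yo} J.-C.~Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984).

\end{thebibliography}

\end{document}
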